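\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
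\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Galois groups of Schubert problems on cominuscule flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Schubert problem on the Cayley plane and on the Freudenthal variety has the full symmetric group as its Galois group. We then find all cominuscule flag varieties with this property. The proofs rest on a study of the conormal vectors to the branch divisor of a Schubert problem. This study also shows that, on any cominuscule flag variety, every Schubert Galois group is generated by involutions.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Background and motivation}

A Schubert problem on a complex flag variety $X=G/P$ is a list $Y_1,\ldots,Y_s$ of Schubert varieties whose codimensions add up to $\dim X$. General translates of these varieties meet transversally in a finite number $d$ of points \cite{Kleiman}, called the solutions. Moving the translates around loops permutes the solutions. The resulting group $\Gamma\subseteq S_d$ is the Galois group of the problem \cite{Harris}. The problem is \emph{enriched} if $\Gamma\neq S_d$.

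The inverse Galois problem of Schubert calculus asks which groups occur on a given flag variety; see the survey \cite{SY}. Its study began with Vakil \cite{Vakil}, who gave a criterion for $\Gamma$ to contain the alternating group and presented Derksen's enriched problem on $\Gr(4,8)$. Brooks, Mart\'in del Campo and Sottile \cite{BMS} proved that $\Gamma$ contains the alternating group for all problems on $\Gr(2,n)$. Sottile and White \cite{SW} proved that $\Gamma$ is doubly transitive for all problems on $\Gr(2,n)$ and $\Gr(3,n)$, and they examined every problem on $\Gr(4,8)$. The groups on $\Gr(4,9)$ are classified in \cite{MSW}.

These works rely on explicit linear algebra, degenerations and machine computation, and they concern groups of type $A$. We know of no earlier determination of the Galois groups of all Schubert problems on the exceptional varieties considered here.

\subsection{Enriched problems on cominuscule varieties}

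In this paper we solve the inverse Galois problem for the two exceptional cominuscule varieties, the Cayley plane $E_6/P_1$ and the Freudenthal variety $E_7/P_7$. Every Schubert problem on either of them has $\Gamma=S_d$.

This is part of Theorem~\ref{thm:main}, which decides for each cominuscule flag variety whether it carries an enriched problem. The varieties that carry none are exactly
\[
\begin{array}{c}
\Gr(k,n) \text{ with } \min(k,n-k)\le 3, \qquad \text{the quadrics},\\[2pt]
\LG(n) \text{ with } n\le 3, \qquad \OG(n,2n) \text{ with } n\le 6, \qquad E_6/P_1, \qquad E_7/P_7 .
\end{array}
\]
For $\Gr(2,n)$ and $\Gr(3,n)$ this sharpens the results of \cite{BMS} and \cite{SW} quoted above. No computer calculation is used.

\subsection{Conormal vectors and local monodromy}

The translates of the $Y_i$ form a simply connected variety, so $\Gamma$ is generated by the local monodromies around the components $D$ of the branch divisor. A transitive group generated by transpositions is symmetric. This classical remark reduces the problem to counting the solutions that ramify over a general point of $D$.

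We count them using the conormal line of $D$. A generator of this line is a tuple $(y_1,\ldots,y_s)$ of nilpotent elements of $\fg$, and a solution $x$ ramifies exactly when every $y_i$ lies in the cotangent space $T_x^*X\subset\fg$. In Theorem~\ref{thm:local} we use the centralizer of the $y_i$ to show that the ramification is always simple. Thus, on every cominuscule variety, $\Gamma$ is generated by involutions.

If two solutions ramify at once, their cotangent spaces meet in $\fg$, although the two points cannot be joined by a line in $X$. This is impossible on the Cayley plane. On the Freudenthal variety it confines $D$ to a short list of divisors, and a parity argument in the root system excludes them.

The description of the ramification locus as a determinant of tangent spaces, which we use in Section~\ref{sec:local}, is familiar from the work of Belkale, Kumar and Ressayre \cite{BKR}.

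\subsection{Next steps}

We do not list the groups that occur on the remaining cominuscule varieties. In particular, the inverse Galois problem for $\LG(n)$ with $n\geq 4$ and for $\OG(n,2n)$ with $n\ge 7$ is not settled here. Corollary~\ref{cor:involutions} constrains the answer, and Remark~\ref{rem:Fano} shows that it must include Weyl groups of type $D$.

\subsection{Notation}

Throughout, $G$ is a simple complex group of adjoint type, with maximal torus $T$, Borel subgroup $B\supset T$, root system $\Phi$ and Weyl group $W$. We identify $\fg$ with $\fg^*$ by the Killing form $(\ ,\ )$. For a parabolic subalgebra $\fq$, the space $\fq^\perp$ is then its nilradical. When $\Phi$ is simply laced, all roots count as long.

Let $\lambda$ be a minuscule coweight, so that $\langle\beta,\lambda\rangle\in\{-1,0,1\}$ for all $\beta\in\Phi$. It defines a grading $\fg=\fn^-\oplus\fl\oplus\fn$ and a parabolic subgroup $P$ with Lie algebra $\fl\oplus\fn$. The variety $X=G/P$ is \emph{cominuscule}; the possibilities appear in Table~\ref{table:n2}. We embed $X$ in projective space by the ample generator of its Picard group.

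For $x\in X$ we write $P_x$ for the stabilizer and $\fn_x=\fp_x^\perp$, so that
\[
T_xX=\fg/\fp_x \qquad\text{and}\qquad T_x^*X=\fn_x .
\]
The $T$-fixed points are the $x_\mu$ with $\mu\in W\lambda$, where $\fn_{x_\mu}$ has the roots $\beta$ with $\langle\beta,\mu\rangle=1$.

We write $\LG(n)$ for the variety of Lagrangian subspaces of $\CC^{2n}$, and $\OG(n,2n)$ for one family of maximal isotropic subspaces of the quadratic space $\CC^{2n}$.

\section{Geometry of cominuscule flag varieties}\label{sec:geometry}

\subsection{Schubert varieties}

\begin{lemma}\label{lem:schubert}
Let $Y\subseteq X$ be a Schubert variety, $Q$ its stabilizer and $O\subseteq Y$ the open $Q$-orbit.
\begin{enumerate}
\item[(i)] A line in $X$ that contains two points of $Y$ lies in $Y$.
\item[(ii)] The complement $Y\setminus O$ has codimension at least $2$ in $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $Y$ is the intersection of $X$ with a linear subspace \cite{Ramanathan}.

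Part (ii) is also known (compare \cite{BP}), and we recall the argument. On $W\lambda$ the Bruhat order agrees with the weak order \cite[Theorem 7.1]{Stembridge}. So, if $Y=\overline{Bx_\mu}$, every $B$-stable prime divisor of $Y$ has the form $\overline{Bx_{s_\alpha\mu}}$ for a simple root $\alpha$. The minimal parabolic subgroup for $\alpha$ then stabilizes $Y$, and it moves $x_\mu$ to $x_{s_\alpha\mu}$. Hence this divisor meets $O$.
\end{proof}

\subsection{Common cotangent vectors of two points}\label{ssec:common}

Let $\gamma_1,\ldots,\gamma_r$ be a maximal set of orthogonal long roots of $\fn$. By \cite{RRS}, the $P$-orbits on $X$ are represented by the points
\[
x^{(j)}=s_{\gamma_1}\cdots s_{\gamma_j}x_\lambda, \qquad 0\le j\le r .
\]
Since $\gamma_1$ is long, the $T$-stable curve joining $x^{(0)}$ to $x^{(1)}$ is a line. Let $\fn^{(j)}$ be the sum of the root spaces $\fg_\beta\subset\fn$ with $\beta$ orthogonal to $\gamma_1,\ldots,\gamma_j$. We set $\fn^{(2)}=0$ if $r<2$.

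\begin{lemma}\label{lem:common}
We have $\fn_{x^{(0)}}\cap\fn_{x^{(j)}}=\fn^{(j)}$. Consequently, if $x\ne x'$ do not lie on a line in $X$, then some $g\in G$ carries $\fn_x$ to $\fn$ and $\fn_x\cap\fn_{x'}$ into $\fn^{(2)}$.
\end{lemma}

\begin{proof}
The point $x^{(j)}$ is $x_\mu$ for $\mu=\lambda-\gamma_1^\vee-\cdots-\gamma_j^\vee$. As $\fn$ is abelian, each root $\beta$ of $\fn$ has $\langle\beta,\gamma_i^\vee\rangle\ge0$ for all $i$. So $\langle\beta,\mu\rangle=1$ if and only if $\beta$ is orthogonal to $\gamma_1,\ldots,\gamma_j$. A pair of points that is not on a line is conjugate to $(x^{(0)},x^{(j)})$ with $j\ge2$, and $\fn^{(j)}\subseteq\fn^{(2)}$.
\end{proof}

The spaces $\fn^{(2)}$ are listed in Table~\ref{table:n2}. In the classical cases they are obtained by deleting rows and columns of matrices. For $E_6$, five of the $16$ roots of $\fn$ are orthogonal to $\gamma_1$, and no two of these five are orthogonal. For $E_7$, ten of the $27$ roots of $\fn$ are orthogonal to $\gamma_1$, and only $\gamma_3$ is also orthogonal to $\gamma_2$. Whenever $\fn^{(2)}$ is a line, it is the long root space $\fg_{\gamma_3}$.

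\begin{table}[htp]
\caption{The cominuscule flag varieties and the spaces $\fn^{(2)}$. We read $\CC^a$ as $0$ when $a\le0$.}
\label{table:n2}
\[
\begin{array}{|c|c|c|}
\hline
X & \fn & \fn^{(2)}\\
\hline\hline
\Gr(k,n) & \Hom(\CC^{n-k},\CC^k) & \Hom(\CC^{n-k-2},\CC^{k-2})\\
\text{quadric of dimension } n & \CC^n & 0\\
\LG(n) & \Sym^2\CC^n & \Sym^2\CC^{n-2}\\
\OG(n,2n) & \wedge^2\CC^n & \wedge^2\CC^{n-4}\\
E_6/P_1 & \CC^{16} & 0\\
E_7/P_7 & \CC^{27} & \CC\\
\hline
\end{array}
\]
\end{table}

\subsection{The variety attached to a space of cotangent vectors}

For a subspace $\fy\subset\fg$, let $H$ be the identity component of its centralizer in $G$ and set
\[
X(\fy)=\{x\in X \mid \fy\subseteq\fn_x\}.
\]

\begin{proposition}\label{prop:Xy}
Suppose $X(\fy)$ is not empty.
\begin{enumerate}
\item[(i)] The group $H$ acts transitively on $X(\fy)$.
\item[(ii)] For $x\in X(\fy)$ and $\varphi\in\fg$, the class of $\varphi$ in $T_xX$ is tangent to $X(\fy)$ if and only if $[\varphi,\fy]\subseteq\fn_x$.
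\item[(iii)] If $O\subseteq X$ is an orbit of a parabolic subgroup $Q$, then $O\cap X(\fy)$ is smooth, with tangent space $T_xO\cap T_xX(\fy)$ at each point $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $x,x'\in X(\fy)$. After conjugation we have $(x,x')=(x^{(0)},x^{(j)})$, and then $\fy\subseteq\fn^{(j)}$. If $\beta$ is orthogonal to the long root $\gamma_i$, then $\beta\pm\gamma_i$ are not roots. Hence the rank one subgroups for $\gamma_1,\ldots,\gamma_j$ lie in $H$, and so $x'\in Hx$.

(ii) Any maximal torus of $P_x$ gives a grading $\fg=\fn^-_x\oplus\fl_x\oplus\fn_x$. Since $\fy$ lies in one graded piece, $\fh$ is graded, and $T_xX(\fy)$ is identified with $\fh\cap\fn_x^-$. Let $\varphi^-$ be the component of $\varphi$ in $\fn^-_x$. Then $[\varphi,\fy]\subseteq\fn_x$ if and only if $[\varphi^-,\fy]=0$.

(iii) Choose the maximal torus inside $P_x\cap Q$. Then $\fq$ is graded too, so $T_xO\cap T_xX(\fy)$ is identified with $\fq\cap\fh\cap\fn^-_x$. This is the tangent space of the orbit $(Q\cap H)x$, which is contained in $O\cap X(\fy)$. The scheme $O\cap X(\fy)$ is therefore smooth at $x$.
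\end{proof}

\section{Local monodromy}\label{sec:local}

\subsection{The incidence variety}\label{ssec:incidence}

Fix a Schubert problem $Y_1,\ldots,Y_s$ on $X$ with $d\ge1$ solutions. Let $Q_i$ be the stabilizer of $Y_i$ and set
\[
E=G/Q_1\times\cdots\times G/Q_s .
\]
A point $e=(e_1,\ldots,e_s)$ of $E$ determines translates $Y_i(e)$. We write $\fq_i$ for the Lie algebra of the stabilizer of $Y_i(e)$, and $O_i\subseteq Y_i(e)$ for the open orbit of that stabilizer. Set
\[
Z=\{(x,e)\in X\times E \mid x\in Y_i(e) \text{ for all } i\},
\]
and let $Z^\circ$ be the open subset where $x\in O_i$ for all $i$.

Both varieties are fibre bundles over $X$. The fibre of $Z^\circ$ over $x$ is a product of $P_x$-orbits, one in each $G/Q_i$, and the fibre of $Z$ is its closure. Hence $Z$ is irreducible of dimension $\dim E$ and $Z^\circ$ is smooth. By Lemma~\ref{lem:schubert}(ii), $Z\setminus Z^\circ$ has codimension at least $2$. The projection $\pi:Z\to E$ is proper of degree $d$, and $\Gamma$ is its monodromy group. Since $Z$ is irreducible, $\Gamma$ is transitive.

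There is a closed subset of $E$ of codimension at least $2$ outside of which the fibres of $\pi$ are finite and contained in $Z^\circ$. Removing it leaves a simply connected variety, over which $\pi$ is a finite map of smooth varieties. It follows that $\Gamma$ is generated by the local monodromies around the irreducible components $D$ of the branch divisor, together with their conjugates. We call these components the \emph{branch divisors}. They are $G$-stable, as $G$ is connected.

Let $e$ be a general point of a branch divisor $D$. Near each point $x$ of the finite set $\pi^{-1}(e)$ there are analytic coordinates in which
\begin{equation}\label{eq:normalform}
\pi(t,z)=(t^{m},z), \qquad m=m(x)\ge1,
\end{equation}
and $D$ is defined by the vanishing of the first coordinate. We say that $x$ is \emph{ramified} if $m(x)\ge2$. The local monodromy around $D$ has one cycle of length $m(x)$ for each $x$.

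\subsection{The conormal line of a branch divisor}

We keep $D$ and $e$ as above. We have $T^*_eE=\bigoplus_i\fq_i^\perp$. Let $y=(y_1,\ldots,y_s)$ span the conormal line of $D$ at $e$, and let $\fy\subset\fg$ be the span of the $y_i$. This space is not zero.

\begin{proposition}\label{prop:conormal}
We have $\sum_i y_i=0$, and a point $x\in\pi^{-1}(e)$ is ramified if and only if $x\in X(\fy)$. For such a point the following hold.
\begin{enumerate}
\item[(i)] Every tuple $(y'_i)$ with $y_i'\in\fq_i^\perp\cap\fn_x$ and $\sum_i y'_i=0$ is a multiple of $y$.
\item[(ii)] The space $\bigcap_i T_xO_i$ is a line, spanned by a vector $\varphi$, say.
\item[(iii)] If $m(x)\ge3$, then $\varphi$ is tangent to $X(\fy)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The tangent space of $Z^\circ$ at $(x,e)$ consists of the classes of tuples $(\varphi;v_1,\ldots,v_s)$ in $\fg$ with $\varphi-v_i\in\fq_i+\fp_x$ for all $i$. So the kernel of $d\pi$ is $\bigcap_iT_xO_i$, and the annihilator of its image is
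\begin{equation}\label{eq:cokernel}
\Big\{(y_i') \ \Big|\ y'_i\in\fq_i^\perp\cap\fn_x,\ \ \sum\nolimits_i y_i'=0\Big\}.
\end{equation}
By \eqref{eq:normalform}, this annihilator is $0$ if $x$ is unramified and is $\CC y$ if $x$ is ramified. At least one point is ramified. This proves everything except (iii).

Up to a unit, the Jacobian of $\pi$ on $Z^\circ$ is the determinant of
\[
\delta:T_xX\longrightarrow\bigoplus_i T_xX/T_xO_i .
\]
If $m(x)\ge3$, then \eqref{eq:normalform} shows that the differential of this determinant vanishes at $(x,e)$. Take $v\in\fp_x$ and move $e_i$ by $\exp(tv)$, keeping $x$ and the other $e_j$ fixed. This is a path in $Z^\circ$. Along it, the $i$-th component of $\delta$ is identified with
\[
\psi\longmapsto\exp(-t\operatorname{ad}v)\,\psi \mod \fq_i+\fp_x .
\]
At $t=0$ the kernel of $\delta$ is spanned by $\varphi$, and the dual of its cokernel is spanned by $y$. Lift $\varphi$ to $\fg$. The derivative of $\det\delta$ at $t=0$ is then a non-zero multiple of
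\[
(y_i,[v,\varphi])=(v,[\varphi,y_i]).
\]
This vanishes for all $v\in\fp_x$, so $[\varphi,y_i]\in\fn_x$ for every $i$. Now apply Proposition~\ref{prop:Xy}(ii).
\end{proof}

\subsection{Fundamental properties of the local monodromy}

\begin{theorem}\label{thm:local}
Let $D$ be a branch divisor of a Schubert problem on a cominuscule flag variety $X$, and let $e$ and $\fy$ be as above.
\begin{enumerate}
\item[\textbf{(Inv)}] The local monodromy around $D$ is an involution. Its $2$-cycles correspond to the points of $\pi^{-1}(e)\cap X(\fy)$.
\item[\textbf{(Tr)}] If this involution is not a transposition, then $\fy$ is conjugate under $G$ to a subspace of $\fn^{(2)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(Inv) We must show that $m(x)\le2$ for all $x\in\pi^{-1}(e)$. The idea is that the $e_i$ can be moved independently by the centralizer $H$ of $\fy$ without leaving $D$.

Let $\cN\subset T^*E$ be the closed set of pairs $(e',y')$ such that $\sum_iy_i'=0$ and all $y_i'$ lie in $\fn_{x}$ for a single $x\in X$. We claim that $\dim\cN\le\dim E$. Divide $X\times E$ into finitely many smooth strata according to the relative position of $x$ with each $e'_i$. The calculation \eqref{eq:cokernel} applies to each stratum. It shows that $\cN$ is the union, over all strata, of the covectors that annihilate the image of a tangent space of the stratum. The tautological $1$-form of $T^*E$ therefore vanishes at a general point of each component of $\cN$. So $\cN$ is isotropic, which proves the claim.

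By Proposition~\ref{prop:conormal}, the conormal variety $\Lambda_D$ of $D$ lies in $\cN$. It is irreducible of dimension $\dim E$, so it is a component of $\cN$. As $e$ is general, $(e,y)$ lies on no other component. For $h=(h_1,\ldots,h_s)\in H^s$, set $he=(h_1e_1,\ldots,h_se_s)$. Since $h_iy_i=y_i$, the pair $(he,y)$ lies in $\cN$. These pairs form an irreducible family through $(e,y)$, so they all lie in $\Lambda_D$. The conditions that make $e$ general in $D$ are open. Thus, for general $h$, the point $he$ is again a general point of $D$, and $y$ spans the conormal line there.

Set $W_i=O_i\cap X(\fy)$, formed at the point $e$. The ramified points over $he$ form the finite set $\bigcap_ih_iW_i$. By Proposition~\ref{prop:Xy}, the $W_i$ are smooth and $H$ acts transitively on $X(\fy)$. Kleiman's theorem \cite{Kleiman} shows that this intersection is transverse for general $h$. Being finite, it has zero tangent space at each of its points $x$. By Proposition~\ref{prop:Xy}(iii), this says
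\[
T_xX(\fy)\cap\bigcap_iT_x(h_iO_i)=0 .
\]
Proposition~\ref{prop:conormal}(iii) now gives $m(x)=2$. The cycle type of the local monodromy does not depend on the general point of $D$, so (Inv) follows.

(Tr) Suppose $x\neq x'$ are both ramified. If they lay on a line in $X$, then Lemma~\ref{lem:schubert}(i) would put this line in every $Y_i(e)$. That is impossible, since $\pi^{-1}(e)$ is finite. As $\fy\subseteq\fn_x\cap\fn_{x'}$, the claim follows from Lemma~\ref{lem:common}.
\end{proof}

\begin{corollary}\label{cor:involutions}
The Galois group of any Schubert problem on a cominuscule flag variety is generated by involutions. If $\fn^{(2)}=0$, it is the full symmetric group.
\end{corollary}

\begin{proof}
The first claim follows from (Inv) and Section~\ref{ssec:incidence}. If $\fn^{(2)}=0$, then (Tr) shows that $\Gamma$ is generated by transpositions. A transitive group generated by transpositions is symmetric.
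\end{proof}

This already treats the Cayley plane.

\section{Branch divisors with several ramified points}\label{sec:several}

In this section we suppose that the local monodromy around a branch divisor $D$ is not a transposition, and we study the cases where $\fn^{(2)}$ is small.

\subsection{Divisors defined by two flags}

For a simple root $\alpha$, let $\fb_\alpha\supset\operatorname{Lie}T$ be the Borel subalgebra whose roots are $\alpha$ and the negative roots other than $-\alpha$. Note that $\alpha$ is simple for $\fb_\alpha$ as well as for $\fb$.

\begin{proposition}\label{prop:two}
Suppose $\dim\fn^{(2)}=1$. After renumbering the $Y_i$ and moving $e$ by an element of $G$, there is a long simple root $\alpha$ such that
\[
\fq_1\supseteq\fb,\qquad \fq_2\supseteq\fb_\alpha,\qquad \fy=\fq_1^\perp\cap\fq_2^\perp=\fg_\alpha .
\]
Moreover, at each ramified point the variety $C=O_1\cap O_2\cap X(\fy)$ has dimension
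\[
\varepsilon=\dim X-\codim Y_1-\codim Y_2 .
\]
\end{proposition}

\begin{proof}
By (Tr), $\fy$ is spanned by a conjugate $y_0$ of a long root vector. Let $I$ be the set of $i$ with $y_i\ne0$. Every tuple $(c_iy_0)$ supported on $I$ with $\sum_i c_i=0$ satisfies the conditions of Proposition~\ref{prop:conormal}(i). Hence $I$ has exactly two elements, say $I=\{1,2\}$.

Since $e$ is general, the conormal vectors of $D$ have no component in the factors $i\ge3$. Therefore
\[
D=D'\times\prod_{i\ge3}G/Q_i
\]
for a $G$-stable prime divisor $D'\subset G/Q_1\times G/Q_2$. The preimage of $D'$ in $G/B\times G/B$ is the closure of an orbit of codimension one. These orbits are represented by the pairs $(\fb,\fb_\alpha)$ with $\alpha$ simple. So we may assume $\fq_1\supseteq\fb$ and $\fq_2\supseteq\fb_\alpha$. Then
\[
y_0\in\fq_1^\perp\cap\fq_2^\perp\subseteq\fb^\perp\cap\fb_\alpha^\perp=\fg_\alpha ,
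\]
and $\alpha$ is long.

With $(e_1,e_2)$ fixed in this way, the $e_i$ with $i\ge3$ are general, and the codimensions of the corresponding $Y_i$ add up to $\varepsilon$. By Kleiman's theorem, a component of $C$ that meets $\bigcap_{i\ge3}Y_i(e)$ does so in codimension $\varepsilon$. This intersection is finite and contains the ramified points, which gives the last claim.
\end{proof}

\subsection{A parity obstruction}

\begin{proposition}\label{prop:parity}
If $\Phi$ is simply laced and $\dim\fn^{(2)}=1$, then the local monodromy around every branch divisor is a transposition.
\end{proposition}

\begin{proof}
Suppose not, and take $\alpha$ as in Proposition~\ref{prop:two}. We compute one integer in two ways.

\smallskip
\emph{The variety $X_0=X(\fg_\alpha)$.}
Let $G_0$ be the centralizer of the cocharacter $\alpha^\vee$. Its roots are those orthogonal to $\alpha$. The normalizer of $\fg_\alpha$ is a parabolic subgroup $G_0U_0$, where $U_0$ has the roots $\gamma$ with $\langle\gamma,\alpha^\vee\rangle>0$. It acts transitively on $X_0$ by Proposition~\ref{prop:Xy}(i).

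Take $x_\mu\in X_0$, so that $\langle\alpha,\mu\rangle=1$. If $\langle\gamma,\alpha^\vee\rangle=1$, then $\gamma-\alpha$ is a root, and so $\langle\gamma,\mu\rangle\ge0$. Hence $U_0$ fixes $x_\mu$ and $X_0=G_0x_\mu$. Thus $\alpha^\vee$ fixes every $x\in X_0$, and it splits the tangent space into weight spaces
\[
T_xX=\cT^0\oplus\cT^{-1}\oplus\cT^{-2}.
\]
Here $\cT^0=T_xX_0$, and $\cT^{-2}$ is a line dual to $\fg_\alpha$. In particular $X_0$ is a connected component of the fixed locus of $\alpha^\vee$.

\smallskip
\emph{First computation.}
Let $x$ be a ramified point. For $i=1,2$ the space $\cT_i=T_xO_i$ is stable under $\alpha^\vee$; write $\cT_i^j$ for its weight spaces. The annihilator of $\cT_1+\cT_2$ in $\fn_x$ is $\fq_1^\perp\cap\fq_2^\perp=\fg_\alpha$. Therefore
\[
\cT_1+\cT_2=\cT^0\oplus\cT^{-1}\qquad\text{and}\qquad\dim(\cT_1\cap\cT_2)=\varepsilon+1 .
\]
The smooth varieties $O_i\cap X_0$ have tangent spaces $\cT_i^0$, so they meet transversally in $X_0$ at $x$. By Proposition~\ref{prop:two}, $\dim(\cT_1^0\cap\cT_2^0)=\varepsilon$. It follows that $\cT_1^{-1}\cap\cT_2^{-1}$ is a line, that is,
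\begin{equation}\label{eq:odd}
\dim\cT_1^{-1}+\dim\cT_2^{-1}-\dim\cT^{-1}=1 .
\end{equation}

\smallskip
\emph{Second computation.}
Let $\cG$ be the set of roots $\gamma$ with $\langle\gamma,\alpha^\vee\rangle=-1$, and let $\cG^+$ and $\cG^-$ be its positive and negative members. Let $\mathcal{L}^\pm$ be the sum of the root spaces for $\cG^\pm$.

A negative root in $\cG$ involves $\alpha$ with non-zero coefficient. Since $\fg_\alpha\subseteq\fq_1^\perp$, such a root does not occur in $\fq_1$. So the weight $-1$ part of $\fq_1$ is $\mathcal{L}^+$. The same argument for $\fb_\alpha$ shows that the weight $-1$ part of $\fq_2$ is $\mathcal{L}^-$.

For $x'\in X_0$, let $f^\pm(x')$ be the dimension of the image of $\mathcal{L}^\pm$ in $\fg/\fp_{x'}$. Then $\dim\cT_1^{-1}=f^+(x)$ and $\dim\cT_2^{-1}=f^-(x)$. We claim that $f^+$ and $f^-$ are constant modulo $2$ on $X_0$.

Each of $\mathcal{L}^\pm$ is stable under a Borel subgroup of $G_0$ containing $T$, and $f^\pm$ is constant on the orbits of that subgroup. So it is enough to compare the $T$-fixed points $x_\mu\in X_0$. These form one orbit under the Weyl group of $G_0$. For $\gamma\in\cG$ the sum $\gamma+\alpha$ is a root, so $\langle\gamma,\mu\rangle\in\{0,-1\}$. Hence
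\[
f^\pm(x_\mu)=-\langle\sigma^\pm,\mu\rangle,\qquad\text{where }\ \sigma^\pm=\sum_{\gamma\in\cG^\pm}\gamma .
\]
It remains to show that $\langle\sigma^\pm,\beta^\vee\rangle$ is even for every root $\beta$ orthogonal to $\alpha$.

The map $\gamma\mapsto-\alpha-\gamma$ interchanges $\cG^+$ and $\cG^-$, and it changes the sign of $\langle\gamma,\beta^\vee\rangle\in\{-1,0,1\}$. So $\langle\sigma^\pm,\beta^\vee\rangle$ has the same parity as the size of
\[
\{\gamma\in\cG\mid\langle\gamma,\beta^\vee\rangle=1\}.
\]
This set carries the involution $\gamma\mapsto s_\beta(-\alpha-\gamma)=\beta-\alpha-\gamma$. A fixed point would satisfy $2\gamma=\beta-\alpha$, which is impossible because all roots have the same length. The set therefore has even size, and the claim is proved.

At a $T$-fixed point of $X_0$ we have $f^++f^-=\dim\cT^{-1}$, and $\dim\cT^{-1}$ is constant on $X_0$. So the left side of \eqref{eq:odd} is even. This is a contradiction.
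\end{proof}

\subsection{Grassmannians of three-planes}

\begin{proposition}\label{prop:Gr3}
For $X=\Gr(3,n)$, the local monodromy around every branch divisor is a transposition.
\end{proposition}

\begin{proof}
Suppose not. We view the $y_i$ as endomorphisms of $\CC^n$ and the $e_i$ as partial flags. By (Tr) and Table~\ref{table:n2}, the $y_i$ have their images in a common line. Write $y_i=v\otimes\xi_i$, with $v\in\CC^n$ and linear forms $\xi_i$, not all zero, such that $\sum_i\xi_i=0$. Let $F_i$ be the smallest member of the flag $e_i$ containing $v$, where we allow $F_i=\CC^n$. Since $y_i\in\fq_i^\perp$, we have $\xi_i(F_i)=0$.

Let $S$ be a ramified solution, so that $v\in S$ and $\xi_i(S)=0$. Let $\varphi:S\to\CC^n/S$ be the vector of Proposition~\ref{prop:conormal}(ii), and write $\bar F_i$ for the image of $F_i$ in $\CC^n/S$. As $\varphi$ is tangent to $O_i$, it maps $S\cap F_i$ into $\bar F_i$. We first show that
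\begin{equation}\label{eq:either}
\varphi(v)=0\qquad\text{or}\qquad\xi_i\circ\varphi=0\ \text{ for all } i .
\end{equation}

Call a family of subspaces transverse if the sum of their annihilators is direct. A general family of subspaces of given dimensions is transverse or has zero intersection.

The pair $(S,e)$ is a general point of a $G$-stable prime divisor in $Z^\circ$. The fibre of $Z^\circ$ over $S$ is a fibre bundle over $A\times A'$, where $A$ parametrizes the tuples of flags induced on $S$, and $A'$ those induced on $\CC^n/S$. A prime divisor in this fibre dominates $A$ or $A'$. So one of the two induced tuples is general.

Suppose the flags on $\CC^n/S$ are general. The forms $\xi_i$ show that the $\bar F_i$ are not transverse, so their intersection is zero. It contains $\varphi(v)$, and so $\varphi(v)=0$.

Suppose instead that the flags on $S$ are general. The $S\cap F_i$ all contain $v$, so they are transverse. The forms $\xi_i\circ\varphi$ annihilate them and have sum zero, so they all vanish. This proves \eqref{eq:either}.

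Now choose a complement to $S$, and use $\Hom(S,\CC^n/S)$ as a chart on $X$. Lift $\varphi$ to an endomorphism
\[
\varphi_i=\begin{pmatrix}a_i&b_i\\ \varphi&c_i\end{pmatrix}
\]
that preserves the flag $e_i$. The curve $\exp(t\varphi_i)S$ lies in $O_i$. In our chart it is
\[
t\varphi+t^2\psi_i+O(t^3),\qquad \psi_i=\tfrac12(c_i\varphi-\varphi a_i).
\]
Since $\varphi_i^2v\in F_i$, we have $\xi_i(c_i\varphi v)+\xi_i(\varphi a_iv)=0$. Hence
\[
\xi_i(\psi_iv)=\xi_i(c_i\varphi v)=-\xi_i(\varphi a_iv),
\]
and this is zero by \eqref{eq:either}.

Thus $y$ annihilates $(\psi_1,\ldots,\psi_s)$, which therefore lies in the image of $\delta$. In other words, there is a vector $\psi$ with $\psi-\psi_i\in T_SO_i$ for all $i$. The arc $t\varphi+t^2\psi$ then lies in every $O_i$ modulo $t^3$. So the fibre of $\pi$ has length at least $3$ at $S$, contrary to (Inv).
\end{proof}

\section{Classification}\label{sec:classification}

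\subsection{Statement}

\begin{theorem}\label{thm:main}
Let $X$ be a cominuscule flag variety.
\begin{enumerate}
\item[\textbf{(Sym)}] Suppose $X$ is the Cayley plane, the Freudenthal variety, a quadric, $\OG(n,2n)$ with $n\le6$, $\LG(n)$ with $n\le3$, or $\Gr(k,n)$ with $\min(k,n-k)\le3$. Then every Schubert problem on $X$ has the full symmetric group as its Galois group.
\item[\textbf{(Enr)}] Every other cominuscule flag variety carries an enriched Schubert problem.
\end{enumerate}
\end{theorem}

\subsection{Lagrangian subspaces and quadratic forms}\label{ssec:LG}

Both parts of the proof use the following description of some problems on $\LG(n)$. For a Lagrangian subspace $\Lambda$, the condition $\dim(L\cap\Lambda)\ge j$ defines a Schubert variety of codimension $j(j+1)/2$.

Let $\Lambda_1,\ldots,\Lambda_4$ be general Lagrangian subspaces. Write $V=\Lambda_1$ and identify $\Lambda_2$ with $V^*$. Then $\Lambda_3$ and $\Lambda_4$ are the graphs of general symmetric forms $q_3$ and $q_4$ on $V$. The Lagrangian subspaces $L$ with
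\[
\dim(L\cap\Lambda_1)\ge k\qquad\text{and}\qquad\dim(L\cap\Lambda_2)\ge n-k
\]
are the spaces $K\oplus K^\perp$ with $K\in\Gr(k,V)$. For $i=3,4$, the intersection of $K\oplus K^\perp$ with $\Lambda_i$ is isomorphic to the radical of $q_i|_K$.

\subsection{Proof of (Sym)}

We use Table~\ref{table:n2} to go through the cases. It is enough to show that all local monodromies are transpositions, and we do this for every problem with $d\geq3$ except one on $\LG(3)$.

\begin{enumerate}
\item[(Case 1)] \emph{The Cayley plane, the quadrics, $\OG(n,2n)$ for $n\le5$, $\LG(n)$ for $n\le2$, and $\Gr(k,n)$ for $\min(k,n-k)\le2$.} Here $\fn^{(2)}=0$, and Corollary~\ref{cor:involutions} applies.

\item[(Case 2)] \emph{The Freudenthal variety and $\OG(6,12)$.} Here $\Phi$ is simply laced and $\fn^{(2)}$ is a line, so Proposition~\ref{prop:parity} applies.

\item[(Case 3)] \emph{The Grassmannians $\Gr(3,n)\cong\Gr(n-3,n)$.} This is Proposition~\ref{prop:Gr3}.

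\item[(Case 4)] \emph{The variety $\LG(3)$.} Its Schubert classes are indexed by strict partitions with parts at most $3$. The Pieri rule \cite{HB} gives
\[
\begin{array}{lll}
\sigma_1^2=2\sigma_2, & \sigma_1\sigma_2=2\sigma_3+\sigma_{21}, & \sigma_1\sigma_3=\sigma_{31},\\
\sigma_1\sigma_{21}=2\sigma_{31}, & \sigma_1\sigma_{31}=2\sigma_{32}, & \sigma_1\sigma_{32}=\sigma_{321}.
\end{array}
\]
A transitive group of degree at most $2$ is symmetric. The problems with more than two solutions are
\[
\sigma_1^6=16,\qquad\sigma_2\sigma_1^4=8,\qquad\sigma_2^2\sigma_1^2=4,\qquad\sigma_{21}\sigma_1^3=4 .
\]

Consider one of the first three, and suppose some local monodromy is not a transposition. Proposition~\ref{prop:two} applies, with $\alpha$ the long simple root. The class $\sigma_2$ is that of the Lagrangians meeting an isotropic plane, and $\alpha$ is a root of the Levi factor of the stabilizer of that plane. So neither $Y_1$ nor $Y_2$ has class $\sigma_2$. Both are then divisors, and $\varepsilon=4$. But $X(\fg_\alpha)$ is the variety of Lagrangians containing a fixed vector, which has dimension $3$. This is a contradiction.

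By Section~\ref{ssec:LG} with $k=1$, the last problem is that of intersecting two general plane conics. Its Galois group is $S_4$. Indeed, it is doubly transitive, since the pairs of conics through two distinct points form an irreducible family, and two simply tangent conics give a transposition. \qed
\end{enumerate}

\subsection{Proof of (Enr)}

Three families remain. We claim no novelty for the examples themselves; see \cite{SY} for a survey of known enriched problems.

\begin{enumerate}
\item[(Case 1)] \emph{$\Gr(k,n)$ with $k\ge4$ and $n-k\ge4$.} Take subspaces $A\subset A'$ of dimensions $k-4$ and $k+4$, and four general subspaces $F_i$ of dimension $n-k$. Ask for $A\subseteq S\subseteq A'$ with $\dim(S\cap F_i)\ge2$ for each $i$. Passing to $A'/A$ turns this into Derksen's problem on $\Gr(4,8)$, which has six solutions and Galois group $S_4$ \cite{Vakil}.

\item[(Case 2)] \emph{$\LG(n)$ with $n\ge4$.} Ask that $L$ contain a given isotropic subspace $U$ of dimension $n-4$, and that it meet four general Lagrangian subspaces in dimensions at least $2,2,2,1$. Passing to $U^\perp/U$ reduces this to $n=4$.

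By Section~\ref{ssec:LG}, the solutions are then the lines in $\PP^3$ that lie on the quadric $q_3$ and are tangent to $q_4$. On each ruling of $q_3$ the tautological bundle is $\mathcal{O}(-1)^{\oplus2}$, so the discriminant of $q_4$ has degree $4$. The eight solutions fall into two blocks of four, one for each ruling. Monodromy preserves this partition.

\item[(Case 3)] \emph{$\OG(n,2n)$ with $n\ge7$.} Ask that $L$ meet three general isotropic planes $K_1,K_2,K_3$. Each condition has codimension $n-2$. Add $(n-3)(n-4)/2$ Schubert divisors, which brings the total codimension to $n(n-1)/2$.

The planes $K_i$ span a non-degenerate subspace $R$ of dimension $6$. Orthogonality gives isomorphisms
\[
\PP(K_1)\to\PP(K_2)\to\PP(K_3)\to\PP(K_1).
\]
Their composite is a general projectivity, so it has two fixed points. Hence there are exactly two triples of mutually orthogonal lines, one line in each $K_i$. Each triple spans a maximal isotropic subspace of $R$.

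The first three conditions therefore define two copies of $\OG(n-3,2n-6)$, consisting of the $L$ that contain one of these two subspaces. As $n-3\ge4$, neither copy is a linear space. So the general Schubert divisors meet each copy in at least two points. Monodromy preserves the resulting partition of the solutions into two blocks. \qed
\end{enumerate}

\begin{remark}\label{rem:Fano}
Enriched problems on Lagrangian Grassmannians can have primitive Galois groups. Let $n=2k+1$ with $k\geq2$. Ask that $L$ meet four general Lagrangian subspaces in dimensions at least $k,\ k+1,\ k,\ k$. By Section~\ref{ssec:LG}, the solutions are the $k$-dimensional subspaces of $\CC^{2k+1}$ isotropic for two general quadratic forms. There are $2^{2k}$ of them, and their Galois group is the Weyl group of type $D_{2k+1}$; see \cite{HK}. For $k=2$ this is a Schubert problem on $\LG(5)$ whose solutions are the sixteen lines on a quartic del Pezzo surface. Its Galois group is primitive and contains no transposition.
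\end{remark}

\begin{thebibliography}{MSW}

\bibitem[BKR]{BKR} P. Belkale, S. Kumar and N. Ressayre, \emph{A generalization of Fulton's conjecture for arbitrary groups}, Math. Ann. 354 (2012).

\bibitem[BP]{BP} M. Brion and P. Polo, \emph{Generic singularities of certain Schubert varieties}, Math. Z. 231 (1999).

\bibitem[BMS]{BMS} C. Brooks, A. Mart\'in del Campo and F. Sottile, \emph{Galois groups of Schubert problems of lines are at least alternating}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem[Ha]{Harris} J. Harris, \emph{Galois groups of enumerative problems}, Duke Math. J. 46 (1979).

\bibitem[HK]{HK} S. Hashimoto and B. Kadets, \emph{38406501359372282063949 and all that: monodromy of Fano problems}, Int. Math. Res. Not. (2022).

\bibitem[HB]{HB} H. Hiller and B. Boe, \emph{Pieri formula for $SO_{2n+1}/U_n$ and $Sp_n/U_n$}, Adv. Math. 62 (1986).

\bibitem[Kl]{Kleiman} S. Kleiman, \emph{The transversality of a general translate}, Compositio Math. 28 (1974).

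\bibitem[MSW]{MSW} A. Mart\'in del Campo, F. Sottile and R. Williams, \emph{Classification of Schubert Galois groups in $Gr(4,9)$}, arXiv:1902.06809.

\bibitem[Ra]{Ramanathan} A. Ramanathan, \emph{Equations defining Schubert varieties and Frobenius splitting of diagonals}, Publ. Math. IH\'ES 65 (1987).

\bibitem[RRS]{RRS} R. Richardson, G. R\"ohrle and R. Steinberg, \emph{Parabolic subgroups with abelian unipotent radical}, Invent. Math. 110 (1992).

\bibitem[SW]{SW} F. Sottile and J. White, \emph{Double transitivity of Galois groups in Schubert calculus of Grassmannians}, Algebr. Geom. 2 (2015).

\bibitem[SY]{SY} F. Sottile and T. Yahl, \emph{Galois groups in enumerative geometry and applications}, arXiv:2108.07905.

\bibitem[St]{Stembridge} J. Stembridge, \emph{On the fully commutative elements of Coxeter groups}, J. Algebraic Combin. 5 (1996).

\bibitem[Va]{Vakil} R. Vakil, \emph{Schubert induction}, Ann. of Math. 164 (2006).

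\end{thebibliography}

\end{document}
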